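# Divisorial ideals with few generators over normal singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruns and Gubeladze proved that a normal semigroup ring has only finitely many divisor classes with a bounded number of generators. We prove this, modulo numerically Cartier classes, for every excellent normal local ring of any characteristic. The number of generators grows at least linearly with the numerical class, and exactly linearly in dimension three. Finiteness in the class group itself follows for rational singularities in characteristic zero, for F-finite strongly F-regular rings, and whenever the strict henselization has finitely generated class group. The last case proves a conjecture of Dao and Kurano.

## 1. Introduction

Throughout, $(R,\mathfrak m)$ is an excellent normal local domain of dimension $d\ge2$, with fraction field $K$. Put $X=\operatorname{Spec}R$ and let $U$ be its regular locus. If a class $c\in\operatorname{Cl}(R)$ is represented by a divisorial fractional ideal $I$, then $\mu(c)$ denotes the minimal number of generators of $I$.

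### Previous results

Bruns and Gubeladze [BG, Theorem 5.1] proved that $\{c:\mu(c)\le m\}$ is finite for positive normal semigroup rings. Their polyhedral proof implicitly gives a linear lower bound for $\mu$. A maximal Cohen–Macaulay (MCM) module of rank one has at most $e(R)$ generators, so they deduced that there are finitely many such modules.

Outside the toric case, the finiteness results I know of concern this weaker Cohen–Macaulay statement.

* Brion [Br] treated modules of covariants for certain group actions.
* Karroum treated graded rings of depth at least 3 with smooth Proj, over an algebraically closed field of characteristic zero (see [DK, Example 4.9]).
* Dao and Kurano [DK, Corollaries 3.4 and 4.8] treated Cohen–Macaulay rings admitting a regular alteration, modulo an equivalence relation defined by Euler characteristics of perfect complexes. They deduced actual finiteness for three-dimensional isolated hypersurface singularities with a suitable resolution.

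Refining a question attributed to Hochster, Dao and Kurano conjectured that there are finitely many rank one MCM modules whenever $\operatorname{Cl}(R^{sh})$ is finitely generated [DK, Conjecture 4.4]. Here $R^{sh}$ is the strict henselization.

For strongly F-regular rings, Polstra [Po] proved that the torsion subgroup of $\operatorname{Cl}(R)$ is finite, and Martin [Ma] bounded its order. Montaño [Mo] recently proved polynomial *upper* bounds for the number of generators of symbolic powers.

### New results

An *alteration* here means a projective, surjective, generically finite morphism $Y\to X$ with $Y$ normal and integral. An *extension* of a divisorial ideal $I$ to an open set $V\subset Y$ is a Cartier divisor $D$ on $V$ such that $\mathcal O_V(-D)=I\mathcal O_V$ over $U$.

Let $G_Y\subset\operatorname{Cl}(R)$ be the subgroup of classes having an extension to $Y$ that is numerically trivial, meaning of degree zero on every curve in the closed fibre. Put
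$$\operatorname{Cl}^\nu(R)=\{c: Nc\in G_Y\text{ for some }N\ge1\text{ and some alteration }Y\}.$$
These are the *numerically $\mathbb Q$-Cartier* classes. The definition is modelled on [BFF, BFFU, Ta].

**Theorem A.** *The set $\operatorname{Cl}^\nu(R)$ is a subgroup, and $\Lambda=\operatorname{Cl}(R)/\operatorname{Cl}^\nu(R)$ is free of finite rank $\rho$. Fix a norm on $\Lambda\otimes\mathbb R$. There is a constant $C$ such that*
$$\|c\|\le C\mu(c)\qquad\text{for all }c\in\operatorname{Cl}(R).$$
*Hence the classes with $\mu(c)\le m$ have only $O(m^\rho)$ images in $\Lambda$. If $d\le3$, then also $\mu(c)\le C(1+\|c\|)$.*

**Theorem B.** *Assume one of the following.*

* *(a) $\operatorname{Cl}(R^{sh})$ is finitely generated.*
* *(b) $R\supset\mathbb Q$, and $H^1(Y,\mathcal O_Y)=0$ for a projective resolution $Y\to X$.*
* *(c) $R$ is F-finite and strongly F-regular.*

*Then $\operatorname{Cl}^\nu(R)$ is finite, $\operatorname{Cl}(R)$ is finitely generated of rank $\rho$, and*
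$$\#\{c\in\operatorname{Cl}(R):\mu(c)\le m\}=O(m^\rho).$$
*In particular, $R$ has finitely many rank one MCM modules up to isomorphism.*

Case (a) proves the Dao–Kurano conjecture, and strengthens it from MCM modules to any bound on the number of generators.

Case (b) includes all rational singularities in characteristic zero. Localizing at the vertex, it therefore covers the invariant rings of all representations of complex reductive groups, by Boutot's theorem. In particular it contains the theorem of [BG], whose statement is independent of the field.

Case (c) improves Polstra's theorem to finite generation of the whole class group.

Finite generation of $\Lambda$ was known for varieties in characteristic zero [BFFU, §5], and finite generation of $\operatorname{Cl}(R)$ in (b) is classical for analytic rings [St]. To my knowledge, the bounds on $\mu$ in this generality, the Dao–Kurano conjecture, and finite generation in (c) are new.

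The results are sharp in three respects.

* Linear growth cannot be improved. The ring $k[[x,y,u,v]]/(xy-uv)$ has class group $\mathbb Z$, with $\mu(j)=|j|+1$.
* The quotient by $\operatorname{Cl}^\nu$ is needed. For $d\le3$, Theorem A shows that $\mu$ is bounded on $\operatorname{Cl}^\nu(R)$, and this group can be infinite, as for the cone over a complex elliptic curve.
* For $d\le 3$, it follows that the Bruns–Gubeladze statement holds *if and only if* $\operatorname{Cl}^\nu(R)$ is finite. The count in Theorem B then has exact order $m^\rho$.

### Method

We compare both $\mu(c)$ and $\|c\|$ with the order of the trace ideal,
$$\tau(c)=\max\{t: II^{-1}\subset\mathfrak m^t\},\qquad I^{-1}=R:_KI.$$
Theorem A is the combination of the next two theorems.

**Theorem C.** *There is $C$ such that $\tau(c)\le C\mu(c)$ for all $c$. If $d\le3$, then also $\mu(c)\le C(1+\tau(c))$.*

**Theorem D.** *$\operatorname{Cl}^\nu(R)$ is a subgroup, $\Lambda$ is free of finite rank, and there is $C$ such that $\|c\|\le C\tau(c)$ and $\tau(c)\le C(1+\|c\|)$ for all $c$.*

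The main step is Proposition 3.2: on a generic surface section, all divisorial ideals become integrally closed up to a single multiplier. Neither theorem assumes that $X$ has a resolution of singularities.

## 2. Preliminaries

Constants $C$, and those implied by $O(\cdot)$, never depend on the divisor class. For a local ring $T$, we write $\operatorname{ord}_T$ for the order with respect to its maximal ideal.

**Base change.** Let $R^*$ be the completion of $R$, its strict henselization, or $R[t]_{\mathfrak mR[t]}$. It is an excellent normal local domain, faithfully flat over $R$, with maximal ideal $\mathfrak mR^*$. Hence $I\mapsto IR^*$ induces an injection of class groups that preserves $\mu$ and $\tau$.

**Izumi's theorem.** Call a discrete valuation $w$ of a finite extension of $K$ *divisorial* if its valuation ring is essentially of finite type over $R$. Since $R$ is analytically irreducible, Rees's form of Izumi's theorem [Re, HS] applies. It gives, for each divisorial $w$ centred at $\mathfrak m$, a constant $C_w$ with
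$$\operatorname{ord}_R(h)\le w(h)\le C_w\operatorname{ord}_R(h)\qquad(0\ne h\in R).\tag{1}$$
The function $c\mapsto w(II^{-1})$ is symmetric and subadditive. So (1) gives
$$\tau\Big(\sum n_ic_i\Big)\le C\sum|n_i|\,\tau(c_i).\tag{2}$$

**Lemma 2.1.** *Let $E$ be any prime divisor on an alteration $Y$. There is $C_E$ such that $v_E(h)\le C_E\operatorname{ord}_R(h)$ for all $0\neq h\in R$.*

*Proof.* Choose $y\in E$ in the closed fibre and put $T=\mathcal O_{Y,y}$. Choose a rational function $\theta$ whose only pole on $\operatorname{Spec}T$ is a simple pole along $E$. Since $\theta$ is not integral over $T$, the ideal $(\mathfrak m_T,\theta^{-1})$ of $T[\theta^{-1}]$ is proper. Let $w$ be a Rees valuation of a maximal ideal containing it. Then $w$ is divisorial and centred at $\mathfrak m$, and $w(\theta)\le-1$. Since $h\theta^{v_E(h)}\in T$, we get $v_E(h)\le w(h)$. Now apply (1). ∎

We also use *avoidance*: a finite module over a local ring with infinite residue field is not a finite union of proper submodules.

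## 3. Proof of Theorem C

### 3.1. A compatible splitting

We use the weak functoriality of big Cohen–Macaulay algebras, due to Hochster–Huneke [HH, 3.9] and André [An, Theorem 1.1.1]:

> Every local homomorphism $T\to T'$ of complete Noetherian local domains extends to a homomorphism $\mathcal B\to\mathcal B'$, where $\mathcal B$ and $\mathcal B'$ are balanced big Cohen–Macaulay algebras over $T$ and $T'$.

Over a regular local ring, such algebras are faithfully flat. The next lemma is a version of Ranganathan's strong direct summand property (compare [HM]).

**Lemma 3.1.** *Let $A$ be a complete regular local ring, and $Q$ a prime with $A/Q$ regular. Let $A^+$ be the integral closure of $A$ in an algebraic closure of its fraction field, and let $Q^+$ be a prime of $A^+$ over $Q$. There is an $A$-linear map $\phi:A^+\to A$ with $\phi(1)=1$ and $\phi(Q^+)\subset Q$.*

*Proof.* Let $^\vee$ denote Matlis duality over $A$. If $F$ is flat and $M$ is finite, then
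$$\operatorname{Ext}^1_A(F,M)=\operatorname{Tor}_1^A(F,M^\vee)^\vee=0.$$
The same holds over $A/Q$.

Let $T\subset A^+$ be a finite $A$-subalgebra and put $Q_T=Q^+\cap T$. Choose $\mathcal B\to\mathcal B'$ as above for $T\to T/Q_T$. The map $A/Q\to\mathcal B'$ is injective with $A/Q$-flat cokernel, so it has a linear retraction. The composite $\mathcal B\to\mathcal B'\to A/Q$ lifts to an $A$-linear map $\mathcal B\to A$, because $\operatorname{Ext}^1_A(\mathcal B,Q)=0$. This lift sends $Q_T$ into $Q$ and sends $1$ to a unit.

Thus evaluation at $1$ is a surjection onto $A$ from the finite module
$$H_T=\{\phi\in\operatorname{Hom}_A(T,A):\phi(Q_T)\subset Q\}.$$
The maps $A^\vee\to H_T^\vee$ are therefore injective, and so is $A^\vee\to\varinjlim_T H_T^\vee$. Dualizing again shows that $\varprojlim_T H_T\to A$ is surjective. A preimage of $1$ is the required map. ∎

### 3.2. The generic surface section

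By base change, we may assume that $R$ is complete with infinite residue field $k$. By Cohen's theorem, $R$ is finite over a complete regular local subring $(A,\mathfrak n)$ with residue field $k$. Write $\mathfrak n=(x_1,\dots,x_d)$, $K_A=\operatorname{Frac}A$ and $n=[K:K_A]$.

Take indeterminates $t=(t_{ij})$, with $1\le i\le d-2$ and $1\le j\le d$. Let $A'$ be the completion of $A[t]_{\mathfrak nA[t]}$, and put
$$y_i=\sum_jt_{ij}x_j,\qquad Q=(y_1,\dots,y_{d-2})A',\qquad B=A'/Q,\qquad R'=R\otimes_AA'.$$
Then $(B,\mathfrak b)$ is a complete regular local ring of dimension two. Let $K_B$ be its fraction field. The ring $R'$ is the completion of $R[t]_{\mathfrak mR[t]}$, so it is a normal local domain. We record three facts.

**(i)** *$\operatorname{ord}_B$ restricts to $\operatorname{ord}_A$. In particular $A\subset B$.*

Indeed, a nonzero form over $k$ does not vanish on the generic two-dimensional subspace of $k(t)^d$. We write $\operatorname{ord}$ for both valuations.

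**(ii)** *The morphism $\operatorname{Spec}B\setminus\{\mathfrak b\}\to\operatorname{Spec}A$ is regular, and in particular flat.*

The source is covered by the open sets $x_j\neq0$. The ring $A[x_j^{-1}][t]/(y)$ is a polynomial ring over $A[x_j^{-1}]$. Finally, $B$ is the completion of an excellent localization of $A[t]/(y)$.

**(iii)** *$L=R'\otimes_{A'}K_B=K\otimes_{K_A}K_B$ is a field.*

By (ii), the punctured spectrum of $R'/QR'=R\otimes_AB$ is normal. It is connected by Grothendieck's theorem [SGA2, XIII 2.1], because $R'$ is a complete local domain of dimension $d$ and $Q$ has $d-2$ generators. Hence it is integral, and $L$ is its function field.

Let $\bar R=R'/P$ be the image of $R'$ in $L$, and let $S$ be its normalization. Then $S$ is a free $B$-module of rank $n$. For a divisorial ideal $I\subset R$, let $J_I\subset S$ be the integral closure of the ideal $IS$.

**Proposition 3.2.** *There is $0\ne g\in B$ such that, for every divisorial ideal $I\subset R$,*
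$$gJ_I\subset I\bar R\subset J_I.$$

*Proof.* Embed $R'$ in $A'^+$ and choose a prime $Q^+$ over $P$. Take $\phi:A'^+\to A'$ as in Lemma 3.1.

The $R$-module $\operatorname{Hom}_A(R,A)$ is torsion-free of rank one, so it embeds in $R$. Base change of this embedding gives an $R'$-linear map
$$\theta:\operatorname{Hom}_{A'}(R',A')\to R'.$$
Since $A\subset B$, tensoring $\theta$ with $K_B$ gives an isomorphism $\operatorname{Hom}_{K_B}(L,K_B)\to L$. Consequently $\theta(\lambda)\in P$ if and only if $\lambda(R')\subset Q$.

Define an $R'$-linear map
$$\Psi:A'^+\to R',\qquad \Psi(z)=\theta\big(r\mapsto\phi(rz)\big).$$
Then $\Psi(Q^+)\subset P$ and $\Psi(1)\notin P$. Let $g_0\ne0$ be the image of $\Psi(1)$ in $\bar R$. It does not depend on $I$.

Let $z\in J_I$. Since $S$ is integral over $\bar R$, there is an equation
$$z^m+a_1z^{m-1}+\dots+a_m=0,\qquad a_j\in I^j\bar R.$$
Lift each $a_j$ to $I^jR'$. The lifted polynomial splits into linear factors over $A'^+$. One of its roots $z'$ therefore reduces to $z$ in $\operatorname{Frac}(A'^+/Q^+)\supset L$.

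We claim that $\Psi(z')\in IR'$. Since $IR'$ is divisorial, we can check this at a height one prime $\mathfrak p$ of $R'$. Write $IR'_{\mathfrak p}=uR'_{\mathfrak p}$. Then $z'/u$ is integral over $R'_{\mathfrak p}$, so it lies in $(A'^+)_{\mathfrak p}$. Thus $\Psi(z')\in uR'_{\mathfrak p}$, which proves the claim.

Write $z=\bar r/\bar s$ with $r,s\in R'$ and $s\notin P$. Then $sz'-r\in Q^+$, so $s\Psi(z')\equiv r\Psi(1)\pmod P$. Hence $g_0z$ is the image of $\Psi(z')$, and it lies in $I\bar R$. Take $g$ to be any nonzero element of $g_0\bar R\cap B$. ∎

### 3.3. Counting generators in dimension two

**Lemma 3.3.** *Let $M'\subset M$ be finite torsion-free $B$-modules with $gM\subset M'$. Then $\mu_B(M)\le(1+\operatorname{ord}g)\,\mu_B(M')$.*

*Proof.* Put $m=\mu_B(M')$. The module $M/M'\cong gM/gM'$ is a submodule of $M'/gM'$. It is therefore a quotient of a submodule of $(B/g)^m$. Such a submodule is zero, or Cohen–Macaulay of dimension one and multiplicity at most $m\operatorname{ord}g$. So it has at most $m\operatorname{ord}g$ generators. ∎

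Put $\gamma=1+\operatorname{ord}g$. Applying the lemma to both inclusions in Proposition 3.2 gives
$$\gamma^{-1}\mu_B(J_I)\le\mu_B(I\bar R)\le\gamma\,\mu_B(J_I).\tag{3}$$

Let $\operatorname{Nm}$ be the norm of $L/K_B$. It restricts to the norm of $K/K_A$.

Fix a divisorial ideal $I\subset R$. For a prime $\mathfrak p\subset A$ of height at most one, $R_{\mathfrak p}$ is a semilocal principal ideal domain. Write $I_{\mathfrak p}=u_{\mathfrak p}R_{\mathfrak p}$. Since $A$ is factorial, there is $a\in A$ with $aA_{\mathfrak p}=\operatorname{Nm}(u_{\mathfrak p})A_{\mathfrak p}$ for all such $\mathfrak p$. For $0\ne f\in I$ put $h_f=\operatorname{Nm}(f)/a$, and define
$$\delta(I)=\min_{0\ne f\in I}\operatorname{ord}h_f.$$
At $\mathfrak p$, the element $h_f$ is a unit multiple of $\operatorname{Nm}(f/u_{\mathfrak p})$, which is divisible by $f/u_{\mathfrak p}$ in $R_{\mathfrak p}$. Hence
$$h_f\in A\cap fI^{-1}\subset II^{-1}.\tag{4}$$

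**Lemma 3.4.** *There is a constant $C_0$, independent of $I$, such that*
$$\delta(I)-C_0\le\mu_B(J_I)-n\le\delta(I).$$

*Proof.* Fix a $B$-basis of $S$. For a finite $B$-submodule $M$ spanning $L$, let $\Delta(M)$ be the fractional ideal generated by the determinants of all $n$-tuples in $M$. Then $\Delta(S)=B$ and $\Delta(zM)=\operatorname{Nm}(z)\Delta(M)$.

Put $J=J_I$ and let $F\subset S$ be its double dual over $B$. Then $F$ is free and $F/J$ has finite length. If $\mathfrak q\subset B$ is a prime of height one, then $\mathfrak p=\mathfrak q\cap A$ has height at most one, by (ii). Principal ideals of the normal ring $S_{\mathfrak q}$ are integrally closed, so $F_{\mathfrak q}=J_{\mathfrak q}=u_{\mathfrak p}S_{\mathfrak q}$. It follows that $\Delta(F)=aB$. The ideal of maximal minors of $J\subset F$ is therefore
$$\mathfrak f=a^{-1}\Delta(J).$$

*Step 1: $\mu_B(J)=n+\operatorname{ord}\mathfrak f$.* This is the formula for contracted modules (compare [Ko]). We give the usual $\mathfrak m$-fullness argument.

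By avoidance, choose $x\in\mathfrak b\setminus\mathfrak b^2$ with two properties:

* $w(x)=w(\mathfrak b)$ for each Rees valuation $w$ of $J$;
* the image of $\mathfrak f$ in the discrete valuation ring $B/x$ has order $\operatorname{ord}\mathfrak f$.

If $z\in F$ and $xz\in\mathfrak bJ$, then $w(z)\ge w(J)$ for all these $w$, so $z\in J$. Thus multiplication by $x$ on the finite length module $F/\mathfrak bJ$ has kernel $J/\mathfrak bJ$. Its cokernel has the same length, so
$$\mu_B(J)=\operatorname{length}F/(\mathfrak bJ+xF).$$
In $F/xF\cong(B/x)^n$, the image of $J$ has colength $\operatorname{ord}\mathfrak f$. The image of $\mathfrak bJ$ therefore has colength $n+\operatorname{ord}\mathfrak f$.

*Step 2: $\delta(I)-C_0\le\operatorname{ord}\mathfrak f\le\delta(I)$.* For $0\ne f\in I$, the inclusion $fS\subset J$ gives $h_f\in\mathfrak f$. This proves the upper bound.

Let $W\subset K_B$ be the valuation ring of $\operatorname{ord}$, and let $\widetilde W$ be its integral closure in $L$. By excellence $\widetilde W$ is finite over $W$. It is a semilocal principal ideal domain containing $S$. By avoidance there is $f\in I$ with $I\widetilde W=f\widetilde W$. Then $J\subset f\widetilde W$. Defining $\Delta$ for $W$-lattices in the same way, we obtain
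$$\operatorname{ord}\Delta(J)\ge\operatorname{ord}\operatorname{Nm}(f)+\operatorname{ord}\Delta(\widetilde W).$$
This is the lower bound, with $C_0=-\operatorname{ord}\Delta(\widetilde W)$. ∎

### 3.4. Conclusion

Let $I\subset R$ represent $c$. Let $v_1,\dots,v_s$ be the normalized valuations of $K$ lying over $\operatorname{ord}_A$. They are divisorial and centred at $\mathfrak m$. For $0\ne h\in A$ we have $\operatorname{ord}_Rh\le v_1(h)\le n\operatorname{ord}h$. So (4) gives $\tau(c)\le n\delta(I)$. By Lemma 3.4 and (3),
$$\delta(I)\le C_0+\gamma\,\mu_B(I\bar R)\le C_0+\gamma\,\mu_A(R)\,\mu(c).$$
Since $\mu(c)\ge1$, this proves $\tau(c)\le C\mu(c)$.

Now suppose $d\le3$. Then $Q$ is zero or principal. Since $IR'$ has depth at least two, $I\otimes_AB=IR'/QIR'$ has positive depth. By (ii), its $B$-torsion has finite length, and is therefore zero. Thus $I\otimes_AB\cong I\bar R$, and
$$\mu(c)\le\mu_A(I)=\mu_B(I\bar R)\le\gamma\,(n+\delta(I)).$$

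Choose $f\in I$ and $f'\in I^{-1}$ with $\operatorname{ord}_R(ff')=\tau(c)$. Since $u_{\mathfrak p}f'\in R_{\mathfrak p}$ for all $\mathfrak p$, we have $a\operatorname{Nm}(f')\in A$. So $h_f$ divides $\operatorname{Nm}(ff')$ in $A$. By (1),
$$\delta(I)\le\operatorname{ord}\operatorname{Nm}(ff')\le n\max_iv_i(ff')\le C\tau(c).$$
This proves Theorem C. ∎

## 4. Proof of Theorem D

The idea of detecting numerically Cartier divisors by comparing the valuations of $I$ and $I^{-1}$ comes from [BFF]. We need a version that is uniform in the class and uses no resolution.

**Lemma 4.1.** *For each alteration $Y$, the function $\tau$ is bounded on $G_Y$.*

*Proof.* Fix a very ample $\mathcal O_Y(1)$. Fujita vanishing over a Noetherian ring [Ke, Theorem 1.5] gives $m_0$ such that $H^i(Y,\mathcal L(m))=0$ for all $i>0$, all $m\ge m_0$ and all nef line bundles $\mathcal L$. By Castelnuovo–Mumford regularity, $\mathcal L(m_0+d)$ is then globally generated. Since $X$ is affine and $Y\to X$ is generically finite, every line bundle on $Y$ has a nonzero section. So $\mathcal O_Y(m_0+d)\cong\mathcal O_Y(-D_0)$ for an effective Cartier divisor $D_0$.

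The ring $T=H^0(Y,\mathcal O_Y)$ is finite over $R$. Fix a $K$-basis $b_1,\dots,b_r\in T$ of the function field of $Y$, and $0\ne b\in R$ with $bT\subset\bigoplus Rb_i$. Fix also a divisorial valuation $w$ of this field centred at $\mathfrak m$.

Let $D$ be a numerically trivial extension of $I$. Choose sections $f$ of $\mathcal O_Y(-D-D_0)$ and $f'$ of $\mathcal O_Y(D-D_0)$ that generate these sheaves at the centre of $w$. Viewing them as rational functions, we have $w(ff')=2w(D_0)$.

Each height one prime $\mathfrak p$ of $R$ lies in $U$, so $f\in IT_{\mathfrak p}$. Hence $bf\in\bigoplus Ib_i$, which gives $w(I)\le w(bf)$. Likewise $w(I^{-1})\le w(bf')$. Therefore
$$\tau([I])\le w(II^{-1})\le2w(b)+2w(D_0).\qquad∎$$

For subgroups $\Gamma'\subset\Gamma\subset\operatorname{Cl}(R)$, say that $\Gamma'$ is *controlled in* $\Gamma$ if $\Gamma/\Gamma'$ is finitely generated and the image of each $c\in\Gamma$ in $(\Gamma/\Gamma')\otimes\mathbb R$ has norm $O(\tau(c))$.

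**Lemma 4.2.** *If $\Gamma_1$ is controlled in $\Gamma$ and $\Gamma_2$ is controlled in $\Gamma_1$, then $\Gamma_2$ is controlled in $\Gamma$.*

*Proof.* Finite generation is clear. Choose $c_i\in\Gamma$ giving a basis of $\Gamma/\Gamma_1$ modulo torsion, and $N\ge1$ killing that torsion. For $c\in\Gamma$ there are integers $n_i=O(\tau(c))$ with
$$c'=N\Big(c-\sum n_ic_i\Big)\in\Gamma_1.$$
By (2), $\tau(c')=O(\tau(c))$. So in $(\Gamma/\Gamma_2)\otimes\mathbb R$ the element $c=c'/N+\sum n_ic_i$ has norm $O(\tau(c))$. ∎

Gabber's weak local uniformization theorem [ILO, Exposé VII, Théorème 1.1] says that a quasi-excellent Noetherian scheme has a finite covering by regular schemes in the alteration topology. Combined with the standard form of such coverings [ILO, Exposé II, §3], it gives the following.

> There are an alteration $Y\to X$, a finite open cover $Y=\bigcup V_j$, and dominant $X$-morphisms $V_j\to X_j$, where each $X_j$ is regular, integral and of finite type over $X$.

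Here Chow's lemma and normalization make $Y$ projective and normal. After a normalized blow-up we may also assume that $\mathfrak m\mathcal O_Y$ is invertible. Every component of the closed fibre is then a prime divisor. Fix this $Y$.

**Proposition 4.3.** *$G_Y$ is controlled in $\operatorname{Cl}(R)$.*

*Proof.* Let $Z\subset Y$ be the preimage of $X\setminus U$. For open $V\subset Y$, let $\mathcal D(V)$ be the group of Cartier divisors on $V$ supported in $Z$. Since $Y$ is normal, this group is free of finite rank. We norm it by the largest absolute value of a coefficient. Two extensions of the same ideal to $V$ differ by an element of $\mathcal D(V)$.

*Step 1: the obstruction to extending.* Let $I$ represent $c$. Since $X_j$ is regular, the reflexive hull of the fractional ideal $I\mathcal O_{X_j}$ is invertible. Its pullback to $V_j$ defines an extension $D_j$ of $I$. On $V_j$ we have
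$$\operatorname{div}f\ge D_j\quad(0\ne f\in I),\qquad\operatorname{div}f'\ge-D_j\quad(0\ne f'\in I^{-1}).\tag{5}$$
So the coefficient of $D_j$ along a prime divisor $E\subset Z$ meeting $V_j$ lies in the interval $[-v_E(I^{-1}),\,v_E(I)]$. This interval has length $v_E(II^{-1})$, which is $O(\tau(c))$ by Lemma 2.1.

Consider the Čech differential
$$\partial:\bigoplus_j\mathcal D(V_j)\to\bigoplus_{i,j}\mathcal D(V_i\cap V_j),\qquad(\beta_j)\mapsto(\beta_i-\beta_j).$$
We have shown that $\kappa=(D_i-D_j)$ has norm $O(\tau(c))$. Its class in $\operatorname{coker}\partial$ does not change if the $D_j$ are replaced by other extensions of $I$. That class is therefore additive in $I$, and it vanishes for principal ideals.

We obtain a homomorphism $\operatorname{Cl}(R)\to\operatorname{coker}\partial$, whose kernel $\Gamma_1$ is controlled in $\operatorname{Cl}(R)$. The group $\Gamma_1$ consists of the classes that have an extension to all of $Y$.

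*Step 2: choosing a small extension.* Let $c\in\Gamma_1$. The image of $\partial$ is free, so $\partial$ has a linear section over its image. Using a fixed section, write $\kappa=\partial\beta$, where $\beta$ has norm $s=O(\tau(c))$. The divisors $D_j-\beta_j$ glue to an extension $D$ of $I$ to $Y$.

Fix $0\ne b\in R$ vanishing on $X\setminus U$. Choose $f\in I$ and $f'\in I^{-1}$ with $\operatorname{ord}_R(ff')=\tau(c)$. By (5), the Cartier divisors
$$F_-=\operatorname{div}(b^sf)-D,\qquad F_+=\operatorname{div}(b^sf')+D$$
are effective. Their sum is $\operatorname{div}(b^{2s}ff')$. By (1), there is an integer $m=O(\tau(c))$ with $v_E(F_\pm)\le m$ for every component $E$ of the closed fibre.

*Step 3: bounding its numerical class.* Fix a very ample $H$ such that the coherent sheaf $\mathcal O_Y(E)\otimes H$ is globally generated for each such $E$. There is then a Cartier divisor $H_E$ in the class of $H$ of the form
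$$H_E=-E+(\text{an effective Weil divisor not containing }E).$$
The Cartier divisor $F_\pm+v_E(F_\pm)H_E$ is effective and does not contain $E$. Hence both classes $(mH\pm D)|_E$ are effective.

Write $N^1$ for the Picard group modulo numerical equivalence. We use two standard facts about an integral projective variety $E$ over a field (see [SGA6, XIII]). First, $N^1(E)$ is free of finite rank. Second, the closed cone $\overline{\operatorname{Eff}}(E)$ spanned by effective Cartier divisors contains no line. For the second, if $\pm\alpha$ both lie in the cone, then $\alpha$ has degree zero on all complete intersection curves of ample divisors, so $\alpha=0$ by the Hodge index theorem.

It follows that the closed convex set
$$\{\alpha\in N^1(E)_{\mathbb R}:H|_E\pm\alpha\in\overline{\operatorname{Eff}}(E)\}$$
is bounded. Thus $D|_E$ has norm $O(m)$. Since $N^1(Y)$ embeds in $\bigoplus_EN^1(E)$, it is finitely generated, and the class of $D$ in it has norm $O(\tau(c))$.

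Taking the class of an extension defines a homomorphism
$$\Gamma_1\to N^1(Y)/\operatorname{im}\mathcal D(Y)$$
with kernel $G_Y$. So $G_Y$ is controlled in $\Gamma_1$. Lemma 4.2 finishes the proof. ∎

*Proof of Theorem D.* Let $G$ be the group of classes having a positive multiple in $G_Y$. By Proposition 4.3:

* $G/G_Y$ is finite;
* $\operatorname{Cl}(R)/G$ is free of finite rank;
* $\|c\|\le C\tau(c)$ for a norm on this lattice.

By definition $G\subset\operatorname{Cl}^\nu(R)$. Conversely, suppose $Nc\in G_{Y'}$ for some alteration $Y'$. By Lemma 4.1, $\tau(jNc)$ is bounded as $j\to\infty$. Hence $\|c\|=0$, that is, $c\in G$. So $G=\operatorname{Cl}^\nu(R)$.

By Lemma 4.1, (2) and the finiteness of $G/G_Y$, the function $\tau$ is bounded on $G$. Choose classes $c_i$ lifting a basis of $\Lambda$, and write $c=\sum n_ic_i+c'$ with $c'\in G$. Then (2) gives $\tau(c)\le C(1+\|c\|)$. ∎

This also completes the proof of Theorem A.

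## 5. Proof of Theorem B

It suffices to show that $\operatorname{Cl}^\nu(R)$ is finite. The other assertions then follow from Theorem A, since a rank one MCM module is reflexive and has at most $e(R)$ generators.

By Theorem D, a class $c$ lies in $\operatorname{Cl}^\nu(R)$ exactly when $\tau(jc)$ is bounded in $j$. Hence $\operatorname{Cl}^\nu(R)$ injects into $\operatorname{Cl}^\nu(R^*)$ for each base change in §2.

We use the following facts about a projective scheme over an algebraically closed field [SGA6, XIII 4.6 and 5.1]. The group $\operatorname{NS}=\operatorname{Pic}/\operatorname{Pic}^0$ is finitely generated, and every numerically trivial line bundle has a positive power in $\operatorname{Pic}^0$.

**Lemma 5.1.** *Let $R$ be strictly henselian, and let $Y\to X$ be projective with geometric closed fibre $Y_0$. Suppose that $\mathcal L\in\operatorname{Pic}(Y)$ restricts to an element of $\operatorname{Pic}^0(Y_0)$. Then $\mathcal L$ is divisible in $\operatorname{Pic}(Y)$ by every integer $m$ invertible in $R$.*

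*Proof.* The Kummer sequence and proper base change give
$$\operatorname{Pic}(Y)/m\hookrightarrow H^2_{\text{ét}}(Y,\boldsymbol\mu_m)\cong H^2_{\text{ét}}(Y_0,\boldsymbol\mu_m).$$
The image of $\mathcal L$ is zero, because $\operatorname{Pic}^0(Y_0)$ is $m$-divisible. ∎

### Case (a)

We may assume $R=R^{sh}$. Let $c\in\operatorname{Cl}^\nu(R)$. For some alteration $Y$ and some $N\ge1$, the class $Nc$ has an extension $D$ such that $\mathcal L=\mathcal O_Y(-D)$ restricts into $\operatorname{Pic}^0(Y_0)$.

The alteration is finite and flat, say of degree $r$, over an open set $U'\subset U$ whose complement in $X$ has codimension at least two. Restriction and the norm give a homomorphism
$$\operatorname{Pic}(Y)\to\operatorname{Pic}(U')=\operatorname{Cl}(R)$$
sending $\mathcal L$ to $rNc$. By Lemma 5.1, $rNc$ is divisible by every power of a prime invertible in $R$. In a finitely generated abelian group, such an element is torsion. So $\operatorname{Cl}^\nu(R)$ lies in the finite torsion subgroup of $\operatorname{Cl}(R)$.

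### Case (b)

The hypothesis is preserved by the regular base change to the completion of $R^{sh}$. So we may assume that $R$ is complete, with algebraically closed coefficient field $k$. The map $\operatorname{Pic}(Y)\to\operatorname{Cl}(R)$ is surjective. By case (a), it suffices to show that $\operatorname{Pic}(Y)\to\operatorname{NS}(Y_0)$ is injective.

Put $Y_j=Y\otimes_RR/\mathfrak m^{j+1}$, and let $\mathcal L$ be in the kernel. By Lemma 5.1, $\mathcal L$ is divisible by every positive integer. Its image in the finitely generated group $\operatorname{NS}(Y_j)$ is therefore zero. So $\mathcal L|_{Y_j}\in\operatorname{Pic}^0(Y_j)$ for every $j$.

By the theorem on formal functions, $\varprojlim H^1(Y_j,\mathcal O_{Y_j})=0$. These spaces are finite-dimensional. So for each $j$ there is $j'>j$ such that $H^1(\mathcal O_{Y_{j'}})\to H^1(\mathcal O_{Y_j})$ is zero. This map is the differential of the homomorphism of connected algebraic groups $\operatorname{Pic}^0(Y_{j'})\to\operatorname{Pic}^0(Y_j)$. In characteristic zero, the homomorphism is therefore zero.

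Thus $\mathcal L|_{Y_j}$ is trivial for all $j$. By formal functions again, $\mathcal L$ has a section that vanishes nowhere on $Y_0$. So $\mathcal L$ is trivial.

### Case (c)

We combine Theorem D with the Krull–Schmidt argument of [Po]. We may assume that $R$ is complete, of characteristic $p$. For $q=p^e$ put
$$\mathfrak a_e=\{h\in R:\phi(h^{1/q})\in\mathfrak m\text{ for all }\phi\in\operatorname{Hom}_R(R^{1/q},R)\}.$$
By strong F-regularity, these ideals decrease and have intersection zero. By Theorem D there is $t$ with $\tau\le t$ on $\operatorname{Cl}^\nu(R)$. By Chevalley's lemma we can fix $e$ with $\mathfrak a_e\subset\mathfrak m^{t+1}$.

Let $I$ represent a class $c\in\operatorname{Cl}^\nu(R)$, and let $I^{(q)}$ be the reflexive hull of $I^q$. Since $\tau(qc)\le t$, there are $f\in I^{(q)}$ and $f'\in(I^{(q)})^{-1}$ with $ff'\notin\mathfrak a_e$. Choose $\phi:R^{1/q}\to R$ with $\phi((ff')^{1/q})=1$, and extend it $K$-linearly. Consider the maps
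$$I\to R^{1/q},\quad y\mapsto y\,(f')^{1/q},\qquad\qquad R^{1/q}\to I,\quad z\mapsto\phi(f^{1/q}z).$$
The first is well defined because $y^qf'\in R$. The second is well defined because $f^{1/q}\in IR^{1/q}_{\mathfrak p}$ at each height one prime $\mathfrak p$. Their composite is the identity of $I$.

So every class in $\operatorname{Cl}^\nu(R)$ is represented by a direct summand of the one finite module $R^{1/q}$. By the Krull–Schmidt theorem, there are only finitely many such classes. ∎

**Corollary 5.2.** *If $R\supset\mathbb Q$ is an isolated singularity of depth at least 3, then the conclusions of Theorem B hold.*

*Proof.* Take a projective resolution $Y\to X$ that is an isomorphism over the punctured spectrum. The dual form of Grauert–Riemenschneider vanishing [Mu] says that the local cohomology of $\mathcal O_Y$ along the closed fibre vanishes in degrees less than $d$. Hence $H^1(Y,\mathcal O_Y)$ embeds in $H^1(X\setminus\{\mathfrak m\},\mathcal O_X)=H^2_{\mathfrak m}(R)=0$, and case (b) applies. ∎

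This proves [DK, Conjecture 4.5] for $\mathbb Q$-algebras of depth at least 3. That conjecture is stated for isolated singularities of dimension at least 3, but some further hypothesis is necessary. On the cone over a complex abelian surface, the nontrivial elements of $\operatorname{Pic}^0$ give infinitely many rank one MCM modules.

## References

Numbering in [An], [BG] and [DK] follows the arXiv versions.

* [An] Y. André, *Weak functoriality of Cohen–Macaulay algebras*, J. Amer. Math. Soc. 33 (2020); arXiv:1801.10010.
* [BFF] S. Boucksom, T. de Fernex, C. Favre, *The volume of an isolated singularity*, Duke Math. J. 161 (2012).
* [BFFU] S. Boucksom, T. de Fernex, C. Favre, S. Urbinati, *Valuation spaces and multiplier ideals on singular varieties*, arXiv:1307.0227.
* [Br] M. Brion, *Sur les modules de covariants*, Ann. Sci. École Norm. Sup. 26 (1993).
* [BG] W. Bruns, J. Gubeladze, *Divisorial linear algebra of normal semigroup rings*, Algebr. Represent. Theory 6 (2003); arXiv:math/0001049.
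* [DK] H. Dao, K. Kurano, *Boundary and shape of Cohen–Macaulay cone*, Math. Ann. 364 (2016); arXiv:1412.2182.
* [HM] R. Heitmann, L. Ma, *Big Cohen–Macaulay algebras and the vanishing conjecture for maps of Tor in mixed characteristic*, Algebra Number Theory 12 (2018).
* [HH] M. Hochster, C. Huneke, *Applications of the existence of big Cohen–Macaulay algebras*, Adv. Math. 113 (1995).
* [HS] R. Hübl, I. Swanson, *Discrete valuations centered on local domains*, J. Pure Appl. Algebra 161 (2001).
* [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).
* [Ke] D. Keeler, *Ample filters of invertible sheaves*, J. Algebra 259 (2003), with corrigendum; arXiv:math/0108068.
* [Ko] V. Kodiyalam, *Integrally closed modules over two-dimensional regular local rings*, Trans. Amer. Math. Soc. 347 (1995).
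* [Ma] I. Martin, *The number of torsion divisors in a strongly F-regular ring is bounded by the reciprocal of F-signature*, arXiv:2009.10694.
* [Mo] J. Montaño, *The symbolic and divisorial analytic spreads are finite*, arXiv:2608.31155.
* [Mu] T. Murayama, *Relative vanishing theorems for $\mathbb Q$-schemes*, Algebr. Geom. 12 (2025).
* [Po] T. Polstra, *A theorem about maximal Cohen–Macaulay modules*, arXiv:2002.04661.
* [Re] D. Rees, *Izumi's theorem*, in Commutative Algebra (Berkeley, 1987), Springer, 1989.
* [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.
* [SGA6] P. Berthelot, A. Grothendieck, L. Illusie, *Théorie des intersections et théorème de Riemann–Roch*, Lecture Notes in Math. 225; Exposé XIII by S. Kleiman.
* [St] U. Storch, *Über die Divisorenklassengruppen normaler komplex-analytischer Algebren*, Math. Ann. 183 (1969).
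* [Ta] S. Takagi, *Finitistic test ideals on numerically $\mathbb Q$-Gorenstein varieties*, arXiv:1709.09383.
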